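\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry,hyperref}

\newtheorem{result}{Result}
\renewcommand{\theresult}{\Alph{result}}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[equation]{Remark}
\numberwithin{equation}{section}

\newcommand{\A}{\mathbb{A}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\fo}{\mathfrak{o}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\Hilb}{\mathrm{Hilb}}
\newcommand{\Fl}{\mathrm{Fl}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\tH}{\widetilde{H}}

\begin{document}

\title{Normalized Hilbert schemes of points}
\author{Claude}
\date{Autonomous unpublished manuscript}

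\begin{abstract}
We study the singularities of the smoothable component of the Hilbert scheme of $d$ points on a smooth complex variety. We prove that its normalization is Gorenstein with rational singularities for $d\le 9$ in every dimension, and for $d\le 11$ on threefolds. Combined with a theorem of Lee, this shows that the smoothable component is not normal for nine or more points in dimension at least eight. The proof expresses the $p$-adic volume of a canonical form as a sum over orders in \'etale algebras, and it bounds the number of orders by using the squaring map to put coordinates on a flag variety.
\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a smooth irreducible quasi-projective complex variety of dimension $n$. The Hilbert scheme $\Hilb^d(X)$ parametrizes subschemes of $X$ of length $d$. It is smooth and irreducible when $n\le 2$ \cite{Fogarty}, but in higher dimension it can be reducible \cite{Iarrobino} and nonreduced \cite{Jelisiejew}. One of its components is distinguished: the closure $H^d(X)$ of the locus of $d$ distinct points. This variety, of dimension $nd$, is called the \emph{smoothable} or \emph{principal} component, and it records all of the ways in which $d$ points of $X$ can collide.

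It is natural to hope that $H^d(X)$ is better behaved than the rest of the Hilbert scheme, and Haiman conjectured that it is always Cohen--Macaulay \cite[Section~5.2]{Haiman}. Lee showed that this fails for nine points in $\A^8$ \cite{Lee}. His example leaves two basic questions unanswered: \emph{is the smoothable component normal, and does its normalization $\tH^d(X)$ have the mild singularities that were expected of it?} We give a negative answer to the first question by giving a positive answer to the second, in a range that contains Lee's example.

\subsection{Statement of results}

Our main result describes the singularities of the normalization. Write $\cO(1)$ for the determinant of the tautological bundle, whose fiber at a subscheme $Z$ is $H^0(\cO_Z)$.

\begin{result}[Theorem~\ref{thm:main}]
Suppose that $d\le 9$ and $n$ is arbitrary, or that $d\le 11$ and $n=3$. Then $\tH^d(X)$ is Gorenstein and has canonical, hence rational, singularities. For $X=\A^n$, its canonical bundle is $\cO(2-n)$.
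\end{result}

The Hilbert scheme is irreducible for $d\le 7$ \cite{CEVV}, and on threefolds it is irreducible for $d\le 11$ \cite{DJNT}. In these cases, Result~A describes the normalization of the entire Hilbert scheme.

By Result~A, the failure of Haiman's conjecture for nine points disappears upon normalizing. This leads to our second result.

\begin{result}[Theorem~\ref{thm:nonnormal}]
If $d\ge 9$ and $n\ge 8$, then the smoothable component $H^d(X)$ is not normal.
\end{result}

Where the Hilbert scheme is already known to be normal, Result~A applies to it directly. In this way we find that the Hilbert scheme of seven points on a threefold has rational singularities (Corollary~\ref{cor:seven}).

\subsection{Context, motivation, and future work}

The earlier positive results that we know of come from explicit local equations. Katz identified the singularity of $\Hilb^4(\A^3)$, up to a smooth factor, with the cone over the Grassmannian $G(2,6)$ \cite{Katz}. The work closest to Result~A is that of Hu \cite{Hu}, who studied the charts around monomial ideals and proved that, on a threefold, $\Hilb^d(X)$ is normal and Gorenstein for $d\le 7$ and has rational singularities for $d\le 6$. These equations quickly become unmanageable as $d$ and $n$ grow.

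We use no equations, and look instead at one-parameter degenerations. Over a discrete valuation ring, a degeneration of $d$ distinct points is the spectrum of an order $R$ in an \'etale algebra $E$ of degree $d$. The tautological bundle of the family differs from that of its normalization by the index $[\cO_E:R]$. Keeping track of this index, we find that the singularities of $\tH^d(X)$ are governed by the series
\begin{equation}\label{eq:series}
\sum_{R\subseteq \cO_E}[\cO_E:R]^{-2}.
\end{equation}
The exponent does not depend on $n$, which is why Result~A holds in every dimension.

Testing singularities by $p$-adic integration is a well-established idea (see, for example, \cite{Batyrev,AA}). Wood and Yasuda used such integrals to relate Bhargava's mass formula for \'etale algebras to $\Hilb^d(\A^2)$ \cite{WY}, and Poonen studied the relation between Hilbert schemes and moduli of rings \cite{Poonen}. The series \eqref{eq:series} is a value of a subring zeta function, a subject studied by Liu \cite{Liu}, Brakenhoff \cite{Brakenhoff}, and Kaplan, Marcinek, and Takloo-Bighash \cite{KMT}, among others. As in \cite{KMT}, we bound the number of orders by the volume of a set defined by congruences. What makes the bound strong enough here is Lemma~\ref{lem:coordinates}, which says that the congruences coming from squares are independent at \emph{every} point of the flag variety.

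Our results are limited in two ways. We do not decide whether $H^d(X)$ is normal for all $d\le 8$, and we do not determine the singularities of $\tH^d(X)$ outside the range of Result~A. Remark~\ref{rmk:limits} explains where the argument stops.

\section{Comparing canonical forms and orders}\label{sec:comparing}

In this section, we reduce Result~A to the convergence of an integral. We first write down a rational canonical form on the smoothable component. We then show that it generates the canonical sheaf of the normalization (Theorem~\ref{thm:canonicalbundle}), and finally we give a criterion for it to be regular on a resolution (Theorem~\ref{thm:criterion}).

\subsection{Background on the smoothable component}\label{sec:background}

We always give $H^d(X)$ its reduced structure. If $Z\subset X$ is a finite subscheme, then some open neighborhood of $Z$ admits an \'etale map to $\A^n$ that restricts to an embedding of $Z$. Near $[Z]$, this induces an \'etale map of Hilbert schemes, under which a subscheme is reduced if and only if its image is. Thus $H^d(X)$ and $\tH^d(X)$ are \'etale locally isomorphic to their counterparts for $\A^n$. For the rest of this section, we set
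\[
H=H^d(\A^n)\;\;\;\text{ and }\;\;\;\tH=\tH^d(\A^n),
\]
and we let $H^\circ\subseteq H$ denote the locus of reduced subschemes. All three varieties are defined over $\Q$.

Let $x_i=(x_{i1},\dots,x_{in})$ denote the coordinates on the $i$th factor of $(\A^n)^d$, and set
\[
\Omega=\bigwedge_{i=1}^d dx_{i1}\wedge\dots\wedge dx_{in}.
\]
For a list $f=(f_1,\dots,f_d)$ of linearly independent polynomials on $\A^n$, let $U_f\subseteq H$ be the open set on which $f$ is a basis of $H^0(\cO_Z)$. Lists of monomials already give an open cover of $H$. Define
\[
\Delta_f=\det\big(f_a(x_i)\big)\;\;\;\text{ and }\;\;\;\eta_f=\Delta_f^{\,2-n}\,\Omega .
\]
The symmetric group acts on $\Delta_f$ by the sign character and on $\Omega$ by its $n$th power. Hence $\eta_f$ is invariant, and it descends to a rational form of top degree on $H$. On $U_f\cap U_g$, the ratio $\Delta_f/\Delta_g$ is the determinant of the change of basis from $g$ to $f$, so it is a unit, and these units are the transition functions of $\cO(1)$.

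A finite scheme is \emph{curvilinear} if it has embedding dimension at most one at each of its points. This is an open condition.

\begin{lemma}\label{lem:curvilinear}
If $[Z]\in U_f$ is curvilinear, then $H$ is smooth at $[Z]$ and $\eta_f$ generates $\omega_H$ at $[Z]$.
\end{lemma}

\begin{proof}
After a linear change of coordinates, we may assume that the first coordinate $t$ embeds $Z$ in $\A^1$. The subschemes with this property form an open subset of the Hilbert scheme. Each is given by a monic polynomial $P(t)$ of degree $d$, together with polynomials $Q_2(t),\dots,Q_n(t)$ of degree less than $d$ that express the remaining coordinates. The coefficients of these polynomials identify the open subset with $\A^{nd}$.

Changing $f$ multiplies $\eta_f$ by a unit, so we may take $f=(1,t,\dots,t^{d-1})$. Then $\Delta_f$ is the Vandermonde determinant of $x_{11},\dots,x_{d1}$. The coefficients of $P$ have Jacobian $\pm\Delta_f$ with respect to these variables. For each $j\ge2$, the values $x_{ij}=Q_j(x_{i1})$ have Jacobian $\Delta_f$ with respect to the coefficients of $Q_j$. The standard volume form of $\A^{nd}$ is therefore $\pm\Delta_f\cdot\Delta_f^{-(n-1)}\Omega=\pm\eta_f$.
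\end{proof}

\subsection{The canonical bundle}

To pass from Lemma~\ref{lem:curvilinear} to a formula for $\omega_{\tH}$, we need to know that the curvilinear locus meets every divisor of $H$. This follows from a dimension count, in which smoothability plays no role.

\begin{lemma}\label{lem:punctual}
Let $P(c,e)$ be the locus of subschemes of $\A^c$ that are supported at the origin and have length $e$ and embedding dimension $c$. If $c\ge 2$ and $e\le 9$, or if $c\in\{2,3\}$ and $e\le 11$, then
\[
\dim P(c,e)\le c(e-1)-2 .
\]
\end{lemma}

\begin{proof}
The locus is empty unless $e\ge c+1$. The subschemes of $\A^2$ of length $e$ supported at the origin form a variety of dimension $e-1$ \cite{Briancon}, which settles the case $c=2$. For $e\le11$, the corresponding locus for $\A^3$ is irreducible \cite{JK}, so it has the dimension $2(e-1)$ of its curvilinear part. This settles the cases $(c,e)=(3,10)$ and $(3,11)$. We treat the remaining cases, where $c\ge3$ and $e\le9$, directly.

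Let $S=\C[t_1,\dots,t_c]$, let $I\subset S$ be the ideal of a point of $P(c,e)$, and let $I^*$ be the graded ideal of lowest-degree forms of elements of $I$. Write $(1,c,h_2,h_3,\dots)$ for the Hilbert function of $S/I^*$, and set
\[
N=\binom{c+1}{2},\qquad s_i=\sum_{j\ge i}h_j,\qquad s=s_2=e-1-c\le 8-c .
\]
We must show that the ideals with a given Hilbert function depend on at most $c(c+s)-2$ parameters.

If $h_3=0$, then $I$ is determined by a subspace of codimension $s$ in $S_2$, which depends on $s(N-s)$ parameters. The inequality $s(N-s)\le c(c+s)-2$ holds for every $s$ when $c=3,4$, for $s\le3$ when $c=5$, and for $s\le2$ when $c\ge6$.

Now assume that $h_3>0$, so that $s\ge2$ and $c\le6$. By Macaulay's theorem \cite[Section~4.2]{BH}, the subspace $S_1I^*_{i-1}\subseteq S_i$ has codimension at most $h_{i-1}^{\langle i-1\rangle}$. The only values we need are $h^{\langle i\rangle}=h$ for $h\le 2\le i$, together with $3^{\langle2\rangle}=4$ and $4^{\langle2\rangle}=5$. Set
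\[
b_2=N-h_2\;\;\;\text{ and }\;\;\; b_i=h_{i-1}^{\langle i-1\rangle}-h_i\;\text{ for } i\ge3 .
\]
Then $I^*$ has at most $b_i$ minimal generators of degree $i$, and once $I^*_{i-1}$ is chosen, $I_i^*$ varies in a Grassmannian of dimension at most $b_ih_i$. Given $I^*$, the ideal $I$ is generated at the origin by lifts of the minimal generators of $I^*$. We can take the higher-order terms of these lifts in a fixed graded complement of $I^*$, so each generator of degree $i$ contributes at most $s_{i+1}$ parameters. The total number of parameters is therefore at most
\begin{equation}\label{eq:parameters}
\gamma+b_2s_3+\sum_{i\ge3}b_is_i,
\end{equation}
where $\gamma$ is the number of parameters for $I_2^*$.

Since $h_3>0$, there is a nonzero cubic form apolar to $I_3^*$. Its first partial derivatives lie in the $h_2$-dimensional space of quadrics apolar to $I_2^*$. If they span a space of dimension $m$, then the cubic is a polynomial in $m$ linear forms. Choosing first the cubic, up to scale, and then the space of quadrics, we obtain
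\begin{equation}\label{eq:gamma}
\gamma\le\max_{1\le m\le \min(h_2,c)}\Big(m(c-m)+\tbinom{m+2}{3}-1+(h_2-m)(N-h_2)\Big).
\end{equation}

If $h_2=1$, then $h_2=\dots=h_{s+1}=1$, and \eqref{eq:parameters} is at most $c-1+(N-1)(s-1)$. For $c=3,4,5,6$, this equals $5s-3$, $9s-6$, $14s-10$, $20s-15$, respectively, while $c(c+s)-2$ equals $3s+7$, $4s+14$, $5s+23$, $6s+34$. In each case the required inequality holds for $s\le 8-c$.

The remaining Hilbert functions allowed by Macaulay's theorem are listed below. Each entry compares the bound given by \eqref{eq:parameters} and \eqref{eq:gamma} with $c(c+s)-2$.
\[
\begin{array}{l|ccc}
(h_2,h_3,\dots) & c=3 & c=4 & c=5\\ \hline
(2,1)     & 11\le16 & 20\le26 & 31\le38\\
(2,1,1)   & 16\le19 & 29\le30 & \\
(2,2)     & 14\le19 & 27\le30 & \\
(3,1)     & 15\le19 & 27\le30 & \\
(2,1,1,1) & 21\le22 & & \\
(2,2,1)   & 19\le22 & & \\
(3,1,1)   & 21\le22 & & \\
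(3,2)     & 19\le22 & & \\
(4,1)     & 17\le22 & &
\end{array}
\]
The blank entries have $e>9$, so this covers every case.
\end{proof}

\begin{theorem}\label{thm:canonicalbundle}
Suppose that $d\le9$, or that $d\le11$ and $n=3$. Then $\eta_f$ generates the canonical sheaf $\omega_{\tH}$ on the preimage of $U_f$. In particular, $\omega_{\tH}\cong\cO(2-n)$ is invertible.
\end{theorem}

\begin{proof}
Consider a subscheme of $\A^n$ of length $e$ and embedding dimension $c$ that is supported at the origin. Some coordinate projection embeds it in $\A^c$, and it is recovered from its image by specifying the other $n-c$ coordinates as elements of the maximal ideal. These subschemes therefore depend on at most $\dim P(c,e)+(n-c)(e-1)$ parameters. Allowing the support to move adds $n$ more. The total is at most $ne$ if $c\le1$, and by Lemma~\ref{lem:punctual} it is at most $ne-2$ if $c\ge2$.

Adding over the points in the support, we see that the noncurvilinear subschemes of length $d$ form a locus of dimension at most $nd-2$. Since normalization is finite, the preimage of this locus has codimension at least two in $\tH$. The sheaf $\omega_{\tH}$ is reflexive, so the theorem follows from Lemma~\ref{lem:curvilinear}.
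\end{proof}

\subsection{Comparing volumes}

Let $K$ be a finite extension of $\Q_p$, with ring of integers $\fo$, uniformizer $\varpi$, and residue field of size $q$. Let $E$ be an \'etale $K$-algebra of degree $d$, and let $\cO_E$ be the integral closure of $\fo$ in $E$. An \emph{order} is an $\fo$-subalgebra $R\subseteq\cO_E$ of finite index. Normalize the Haar measure $du$ on $E^n$ so that $\cO_E^n$ has volume one, and define
\[
I_n(E)=\int [\cO_E:\fo[u]]^{\,n-2}\,du,
\]
where the integral runs over those $u\in\cO_E^n$ for which $\fo[u]=\fo[u_1,\dots,u_n]$ is an order. The tuples that generate a given order $R$ lie in $R^n$, which has volume $[\cO_E:R]^{-n}$. Thus
\begin{equation}\label{eq:contribution}
\text{each order $R$ contributes at most $[\cO_E:R]^{-2}$ to $I_n(E)$.}
\end{equation}

Fix a resolution of singularities $Y\to\tH$ that is defined over $\Q$ and is an isomorphism over $H^\circ$, and let $Y_f\subseteq Y$ be the preimage of $U_f$.

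\begin{theorem}\label{thm:criterion}
Suppose that $I_n(E)$ is finite for every $p$-adic field $K$ and every \'etale $K$-algebra $E$ of degree $d$. Then $\eta_f$ is regular on $Y_f$ for every list $f$ of $d$ distinct monomials.
\end{theorem}

\begin{proof}
Let $\cU_f$ be the open subscheme of $\Hilb^d(\A^n_\Z)$ on which $f$ is a basis. For a $p$-adic field $K$, consider the volume
\[
V_K=\int_{\cU_f(\fo)\cap H^\circ(K)}|\eta_f| .
\]
We first show that $V_K$ is finite. A point of $H^\circ(K)$ is the kernel of a surjection from $K[t_1,\dots,t_n]$ onto an \'etale algebra $E$ of degree $d$, and there are only finitely many such algebras up to isomorphism. For each $E$, sending a tuple of algebra generators $u\in E^n$ to the corresponding kernel defines a map $\Theta_E$ from an open subset of $E^n$ to $H^\circ(K)$. The images of these maps cover $H^\circ(K)$.

Over $\overline K$, the $d$ homomorphisms $E\to\overline K$ identify $E^n\otimes\overline K$ linearly with $(\A^n)^d$, and they identify $\Theta_E$ with the quotient by the symmetric group. It follows that $\Theta_E$ is \'etale and that
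\[
|\Theta_E^*\eta_f|=C_E\,\big|\det\big(f_1(u),\dots,f_d(u)\big)\big|^{2-n}\,du,
\]
where $C_E$ is a positive constant and the determinant is computed in an $\fo$-basis of $\cO_E$. If $\Theta_E(u)$ lies in $\cU_f(\fo)$, then $\fo[u]$ is an order with basis $f_1(u),\dots,f_d(u)$, so the determinant has absolute value $[\cO_E:\fo[u]]^{-1}$. Therefore
\[
V_K\le\sum_E C_E\,I_n(E)<\infty .
\]

Now suppose that $\eta_f$ has a pole along a prime divisor $D$ of $Y_f$. Choose a point $y\in D(\overline\Q)$ at which $D$ is smooth and through which no other component of the divisor of $\eta_f$ passes. Let $K_0$ be a number field over which $D$ and $y$ are defined. The image of $y$ in $\cU_f(K_0)$ is integral at all but finitely many finite places; let $K$ be the completion at a place where it is integral. Since $\cU_f(\fo)$ is open in $\cU_f(K)$, its preimage in $Y(K)$ is a neighborhood of $y$. In suitable analytic coordinates centered at $y$, we have
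\[
\eta_f=(\text{unit})\cdot z_1^{-m}\,dz_1\wedge\dots\wedge dz_{nd}\;\;\;\text{ with }\;\;\;m\ge1,
\]
so the integral of $|\eta_f|$ over every neighborhood of $y$ diverges. The complement of $H^\circ(K)$ in $Y(K)$ has measure zero, so $V_K$ is infinite, a contradiction.
\end{proof}

\section{Counting orders}\label{sec:counting}

In this section, we verify the hypothesis of Theorem~\ref{thm:criterion}. We construct coordinates on a flag variety (Lemma~\ref{lem:coordinates}), use them to bound the number of orders with given elementary divisors (Proposition~\ref{prop:count}), and then sum the bounds (Theorem~\ref{thm:convergence}). Throughout, $K$ and $E$ are fixed and $r=d-1$.

\subsection{Coordinates from squares}

Let $\Fl$ be the variety of complete flags $F_1\subset\dots\subset F_r=E/K$, which has dimension $\binom r2$. Let $G\subset E^r$ be the open set of tuples $x=(x_1,\dots,x_r)$ for which $x_0=1,x_1,\dots,x_r$ is a basis of $E$. Taking $F_l$ to be the span of the images of $x_1,\dots,x_l$ defines a smooth surjection $\pi:G\to\Fl$. We define functions $c_{lk}$ on $G$ by
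\begin{equation}\label{eq:squares}
x_l^2=\sum_{k=0}^r c_{lk}\,x_k\;\;\;\text{ for }\;\;\;l=1,\dots,r .
\end{equation}

\begin{lemma}\label{lem:coordinates}
Every point of $\Fl(K)$ has a compact open neighborhood $W$ over which $\pi$ admits a $K$-analytic section with the following property: the pullbacks of the functions $c_{lk}$ with $1\le l<k\le r$ form a system of analytic coordinates on $W$.
\end{lemma}

\begin{proof}
Fix $F\in\Fl(K)$, and let $\Psi:G\to\A^{rd}$ be the map given by all of the functions $c_{lk}$. Its source and target have the same dimension. We claim that $\Psi$ is \'etale at a general point of the fiber $\pi^{-1}(F)$.

To prove the claim, we extend scalars to $\overline K$ and regard $E\otimes\overline K$ as the algebra of functions on a set $\Sigma$ with $d$ elements. A tangent vector to $G$ at $x$ has the form $(\delta x_1,\dots,\delta x_r)$ for a unique linear endomorphism $\delta$ of this algebra with $\delta(1)=0$. Differentiating \eqref{eq:squares}, we see that the tangent vector is killed by $d\Psi$ exactly when
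\[
\delta(x_l^2)=2x_l\,\delta(x_l)\;\;\;\text{ for }\;\;\;l=1,\dots,r.
\]
For $z\in\Sigma$, let $\delta_z$ be the composition of $\delta$ with evaluation at $z$. The equations above are equivalent to
\[
\delta_z\big((x_l-x_l(z))^2\big)=0\;\;\;\text{ for all $l$ and all $z$.}
\]
Let $\fm_z$ be the $r$-dimensional space of functions that vanish at $z$. It follows that $d\Psi$ is injective at $x$ provided that, for every $z\in\Sigma$,
\begin{equation}\label{eq:basis}
(x_1-x_1(z))^2,\;\dots,\;(x_r-x_r(z))^2\;\text{ is a basis of }\fm_z .
\end{equation}

The fiber $\pi^{-1}(F)$ is an open subset of a vector space, so it is irreducible, and \eqref{eq:basis} is an open condition on it. It is therefore enough to satisfy \eqref{eq:basis} for one $z$ at a time. Subtracting constants, we can choose $x\in\pi^{-1}(F)$ with every $x_l$ in $\fm_z$. Subtracting from each $x_l$ a combination of $x_1,\dots,x_{l-1}$, we can then find distinct points $z_1,\dots,z_r$ of $\Sigma\setminus\{z\}$ such that $x_l(z_l)\ne0$ and $x_l(z_i)=0$ for $i<l$. The squares $x_l^2$ have the same triangular pattern of zeros, so they are linearly independent. This proves the claim.

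Since $K$ is infinite, $\Psi$ is \'etale at some $K$-point $x$ of $\pi^{-1}(F)$. In particular, the differentials $dc_{lk}$ with $l<k$ are independent at $x$. Their common kernel and the kernel of $d\pi$ are two subspaces of $E^r$ of codimension $\binom r2$, so they have a common complement $T$. By the inverse function theorem, both $\pi$ and $(c_{lk})_{l<k}$ restrict to analytic isomorphisms on a neighborhood of $x$ in $x+T$. The inverse of the first is the required section.
\end{proof}

\subsection{Orders of a given type}

The quotient $M=\cO_E/\fo$ is a free $\fo$-module of rank $r$. We say that a sublattice of $M$ has \emph{type} $a=(a_1,\dots,a_r)$, where $0\le a_1\le\dots\le a_r$, if it is spanned by $\varpi^{a_1}m_1,\dots,\varpi^{a_r}m_r$ for some basis $m_1,\dots,m_r$ of $M$. The type of an order $R$ is the type of $R/\fo$. Set
\[
|a|=\sum_{l}a_l\;\;\;\text{ and }\;\;\;\varphi(a)=\sum_{l<k}\min(a_k-a_l,\;a_l).
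\]
An order of type $a$ has index $q^{|a|}$.

\begin{proposition}\label{prop:count}
There is a constant $C$, depending only on $K$ and $E$, such that the number of orders of type $a$ is at most $C\,q^{\varphi(a)}$ for every $a$.
\end{proposition}

\begin{proof}
The group $\GL(M)$ acts transitively on the sublattices of type $a$. In a suitable basis, a stabilizer consists of the matrices $g$ with $g_{kl}\in\varpi^{a_k-a_l}\fo$ for all $l<k$. Those that are also congruent to the identity modulo $\varpi$ have measure at least $q^{-r^2-\sum_{l<k}(a_k-a_l)}$ in the space of all matrices over $\fo$. Thus the number $N_a$ of sublattices of type $a$ satisfies
\begin{equation}\label{eq:lattices}
N_a\le q^{r^2}\,q^{\sum_{l<k}(a_k-a_l)} .
\end{equation}

For $F\in\Fl(K)$, let $R_a(F)\subseteq\cO_E$ be the preimage of the lattice
\[
\sum_{l=1}^r\varpi^{a_l}(F_l\cap M)\subseteq M.
\]
This lattice has type $a$ and depends $\GL(M)$-equivariantly on $F$. Consequently, for the $\GL(M)$-invariant probability measure on $\Fl(K)$, the number of orders of type $a$ equals
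\begin{equation}\label{eq:proportion}
N_a\cdot\vol\{F\in\Fl(K)\mid R_a(F)\text{ is a ring}\}.
\end{equation}

Since $\Fl(K)$ is compact, it is covered by finitely many neighborhoods as in Lemma~\ref{lem:coordinates}. Let $W$ be one of them. For $F\in W$, let $1,x_1,\dots,x_r$ be the basis of $E$ given by the section, and let $\xi_0,\dots,\xi_r$ be the dual basis. By compactness of $W$, there is an integer $b$, independent of $F$ and $a$, such that
\[
\varpi^bx_l\in\cO_E\;\;\;\text{ and }\;\;\;\varpi^b\xi_k(\cO_E)\subseteq\fo\;\;\;\text{ for all $l$ and $k$.}
\]
The first condition gives $\varpi^{a_l+b}x_l\in R_a(F)$. For $k\ge1$, the functional $\xi_k$ vanishes on $1,x_1,\dots,x_{k-1}$, so the second gives $\xi_k(R_a(F))\subseteq\varpi^{a_k-b}\fo$. If $R_a(F)$ is a ring, we may apply $\xi_k$ to the square of $\varpi^{a_l+b}x_l$, and we find that
\[
c_{lk}\in\varpi^{a_k-2a_l-3b}\,\fo\;\;\;\text{ for all }\;\;\;l<k .
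\]
The functions $c_{lk}$ with $l<k$ are bounded coordinates on $W$, and the invariant measure has bounded density in these coordinates. The volume in \eqref{eq:proportion} is therefore at most a constant times
\[
q^{-\sum_{l<k}\max(a_k-2a_l,\,0)} .
\]
Multiplying by \eqref{eq:lattices} finishes the proof, because
\[
(a_k-a_l)-\max(a_k-2a_l,0)=\min(a_k-a_l,a_l).\qedhere
\]
\end{proof}

\subsection{Summing over types}

In view of \eqref{eq:contribution}, we need to compare $\varphi(a)$ with $2|a|$.

\begin{lemma}\label{lem:inequality}
For real numbers $0\le a_1\le\dots\le a_{10}$, we have $\varphi(a)\le2|a|$. If equality holds, then
\[
a_3\le 2a_1\;\;\;\text{ and }\;\;\;|a|\le10a_1+10a_3 .
\]
\end{lemma}

\begin{proof}
Set $(t_1,\dots,t_{10})=(0,0,0,0,1,1,3,3,5,7)$. We bound the term of $\varphi(a)$ indexed by $l<k$ by $a_l$ if $l\le t_k$, and by $a_k-a_l$ if $l>t_k$. In the resulting linear form, the coefficient of $a_i$ is
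\[
(2i-11)-t_i+2\cdot\#\{k\mid t_k\ge i\}.
\]
For $i=1,\dots,10$, these coefficients are $3,1,3,1,2,2,2,2,2,2$. Hence
\[
\varphi(a)\le2|a|-(a_2-a_1)-(a_4-a_3)\le 2|a| .
\]

If equality holds, then $a_2=a_1$ and $a_4=a_3$, and moreover $a_k\le2a_l$ whenever $t_k<l<k$. Applying the last condition to the pairs $(1,4)$, $(2,6)$, $(4,8)$, $(6,9)$, and $(8,10)$ gives
\[
a_4\le2a_1,\qquad a_6\le2a_1,\qquad a_8\le2a_3,\qquad a_9\le4a_1,\qquad a_{10}\le4a_3 .
\]
Since $a_5\le a_6$ and $a_7\le a_8$, both assertions follow.
\end{proof}

\begin{theorem}\label{thm:convergence}
The integral $I_n(E)$ is finite if $d\le10$, and also if $d=11$ and $n=3$.
\end{theorem}

\begin{proof}
Let $I(a)$ be the contribution of the orders of type $a$ to $I_n(E)$. By \eqref{eq:contribution} and Proposition~\ref{prop:count},
\begin{equation}\label{eq:firstbound}
I(a)\le C\,q^{\varphi(a)-2|a|}.
\end{equation}
The number of types with a given value of $|a|$ grows polynomially in $|a|$. It therefore suffices to bound $I(a)$ by a constant times $q^{-\epsilon|a|}$ for some $\epsilon>0$.

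Suppose first that $d\le10$, so that $r\le9$. Inserting zeros at the beginning of $a$ changes neither $\varphi(a)$ nor $|a|$, so Lemma~\ref{lem:inequality} applies with $a_1=0$. In that case, equality forces $a=0$. The function $\varphi(a)-2|a|$ is thus negative on the compact set of nonnegative increasing real vectors with $|a|=1$. As it is continuous and homogeneous of degree one, it is at most $-\epsilon|a|$ for some $\epsilon>0$.

Now suppose that $d=11$ and $n=3$, so that $r=10$. Here we need a second bound. Suppose that $u\in\cO_E^3$ generates an order of type $a$, and let $v_1,v_2,v_3\in M$ be the images of its entries. They lie in the span of $\varpi^{a_1}m_1,\dots,\varpi^{a_{10}}m_{10}$ for some basis of $M$, and in particular they lie in $\varpi^{a_1}M$. Some nontrivial linear combination of the three has no component along $m_1$ or $m_2$. After rescaling, we obtain
\[
\alpha_1v_1+\alpha_2v_2+\alpha_3v_3\in\varpi^{a_3}M,
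\]
where every $\alpha_i$ lies in $\fo$ and one of them equals $1$. This condition depends on the other two coefficients only modulo $\varpi^{a_3-a_1}$, so there are at most $3q^{2(a_3-a_1)}$ conditions to consider. Each of them cuts out a subset of $(\varpi^{a_1}M)^3$ of volume $q^{-20a_1-10a_3}$. The integrand equals $q^{|a|}$, so
\begin{equation}\label{eq:secondbound}
I(a)\le 3\,q^{|a|-22a_1-8a_3}.
\end{equation}

If $a$ is a nonzero real vector for which the exponent in \eqref{eq:firstbound} is not negative, then Lemma~\ref{lem:inequality} gives $a_1>0$ and
\[
|a|-22a_1-8a_3\le 2a_3-12a_1\le-8a_1<0 .
\]
Thus the minimum of the exponents in \eqref{eq:firstbound} and \eqref{eq:secondbound} is negative for every $a\ne0$. By compactness and homogeneity, it is again at most $-\epsilon|a|$ for some $\epsilon>0$.
\end{proof}

\section{Determining the singularities}

We now combine Sections~\ref{sec:comparing} and~\ref{sec:counting}. As before, $X$ is a smooth irreducible quasi-projective complex variety of dimension $n$.

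\begin{theorem}\label{thm:main}
Suppose that $d\le 9$, or that $d\le 11$ and $n=3$. Then $\tH^d(X)$ is Gorenstein and has canonical, hence rational, singularities. For $X=\A^n$, its canonical bundle is $\cO(2-n)$.
\end{theorem}

\begin{proof}
By Subsection~\ref{sec:background}, we may assume that $X=\A^n$. Theorem~\ref{thm:canonicalbundle} shows that $\omega_{\tH}\cong\cO(2-n)$ is invertible, with local generators $\eta_f$. By Theorems~\ref{thm:criterion} and~\ref{thm:convergence}, these generators are regular on a resolution. In other words, $\tH$ has canonical singularities. In characteristic zero, canonical singularities are rational, and in particular Cohen--Macaulay (\cite{Elkik}; see also \cite[Theorem~5.22]{KM}). A Cohen--Macaulay variety with invertible canonical sheaf is Gorenstein.
\end{proof}

\begin{remark}\label{rmk:limits}
Both halves of the proof break down shortly beyond this range. For $d=10$, the subschemes of $\A^5$ that are supported at one point and have Hilbert function $(1,5,4)$ form a family of dimension $5+4\cdot11=49$. This is the dimension of a divisor in $H^{10}(\A^5)$, so Lemma~\ref{lem:punctual} is false for $(c,e)=(5,10)$. For $d=13$, the series \eqref{eq:series} diverges. Indeed, every lattice whose type has eight entries equal to $m$ and four equal to $2m$ defines an order (compare \cite{Brakenhoff}); there are at least $q^{32m}$ of these, and each has index $q^{16m}$.
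\end{remark}

\subsection{Failure of normality}

The main theorem of \cite{Lee} states that $H^9(\A^8)$ is not Cohen--Macaulay. Comparing this with Theorem~\ref{thm:main} gives the following.

\begin{theorem}\label{thm:nonnormal}
If $d\ge9$ and $n\ge8$, then $H^d(X)$ is not normal.
\end{theorem}

\begin{proof}
The variety $\tH^9(\A^8)$ is Cohen--Macaulay by Theorem~\ref{thm:main}, while $H^9(\A^8)$ is not. Hence $H^9(\A^8)$ is not normal.

For $n\ge8$, consider the open subset of $\Hilb^9(\A^n)$ on which the projection to $\A^8$ restricts to an embedding. It is the total space of the sum of $n-8$ copies of the tautological bundle on $\Hilb^9(\A^8)$, and its reduced subschemes are exactly those with reduced image. Thus $H^9(\A^n)$ has an open subset that is a vector bundle over $H^9(\A^8)$, so it is not normal.

The nonnormal locus of $H^9(\A^n)$ is closed and invariant under scaling. Taking a limit as the scaling factor tends to zero, we find that it contains a subscheme supported at the origin. An \'etale chart transports this subscheme to a subscheme $Z\subset X$ at which $H^9(X)$ is not normal. Finally, let $Z'$ consist of $d-9$ distinct points of $X$ away from $Z$. Taking unions identifies $H^d(X)$, \'etale locally at $[Z\cup Z']$, with the product of $H^9(X)$ near $[Z]$ and a smooth variety. Therefore $H^d(X)$ is not normal at $[Z\cup Z']$.
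\end{proof}

\subsection{Seven points on a threefold}

We close with the one case in which Hu proved that the Hilbert scheme is normal without deciding whether its singularities are rational.

\begin{corollary}\label{cor:seven}
If $X$ is a smooth quasi-projective threefold, then $\Hilb^7(X)$ has rational singularities.
\end{corollary}

\begin{proof}
The scheme $\Hilb^7(X)$ is irreducible \cite{CEVV} and normal \cite{Hu}. It therefore coincides with $\tH^7(X)$, and Theorem~\ref{thm:main} applies.
\end{proof}

\end{document}
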